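\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\om}{\omega}
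\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\bos}{{\operatorname{bos}}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}

\title[The superstring integrand and its ultraviolet finiteness]{The superstring integrand on stable supercurves and its ultraviolet finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every genus, and for all physical external states, integrating out the odd moduli and summing over spin structures turns the chiral superstring integrand into a form with logarithmic poles on the Deligne--Mumford space. We deduce that all type II and heterotic amplitudes in flat space are finite in the presence of an infrared mass, whose square, for real momenta, can be any nonreal number.
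\end{abstract}

\maketitle

\section{Introduction}

A genus $g$ amplitude of superstring theory is meant to be an integral over the moduli space of supercurves with Neveu--Schwarz (NS) and Ramond punctures (see \cite{W1}). This space is not compact, so the first question is whether the integral converges. Felder, Kazhdan and Polishchuk \cite{FKP}, following Deligne, compactified it by stable supercurves (see also \cite{MZ}). They showed that the super Mumford form has a simple pole along the Ramond boundary and a double pole along the NS boundary.

The double pole is the tachyon. Physicists expect that the sum over spin structures (the GSO projection) removes it, and that the only divergences left are the infrared ones caused by massless particles. This is the content of the assertion that the theory is ultraviolet finite and free of tachyons (see \cite{W1}, \cite{Sen}). Our goal is to prove this assertion for closed superstrings in flat ten-dimensional space, in every genus and for all external states.

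There are two difficulties. First, the usual formulas for the integrand break down where the spin structure has sections, in particular on the whole odd component. Second, the cancellation has to be seen after integration over the odd moduli, and there is no holomorphic way to perform this integration, since the moduli space is not projected (see \cite{DW}, \cite{CDN}).

Let $V=\C^{10}$ with its standard bilinear form. We fix $g$ and $n=n_{NS}+n_R\ge1$, with $2g-2+n>0$ and $n_R$ even, and momenta
$$k_1,\ldots,k_n\in V,\qquad \sum k_i=0,\qquad k_i^2\in2\Z.$$
Set $\ov{\MM}=\ov{\MM}_{g,n}$ and $N=3g-3+n$, and let $\De_\MM\subset\ov{\MM}$ be the boundary. With a system $v$ of physical states of momenta $k_i$ we associate the {\it chiral integrand} $\si_v$. It is a holomorphic section of the Berezinian on the moduli space of supercurves, depending on loop momenta $p\in V^g$. Its dependence on $p$ is recorded by a sheaf $\GG$ on $\ov{\MM}$ with a flat logarithmic connection, whose sections are polynomials in $p$ times a Gaussian (see Sec.\ \ref{chiral-sec}). To integrate out the odd moduli we use a {\it slicing}, which is a smooth family of purely odd slices, compatible with the boundary (see Sec.\ \ref{slicing-sec}).

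\bigskip

\noindent
{\bf Theorem A}. {\it Slicings of the moduli space of stable supercurves exist. For any slicing, the integral of $\si_v$ over the slices, summed over spin structures, is a closed smooth $N$-form $a_v$ on $\ov{\MM}$, with values in $\GG$ and with only logarithmic poles along $\De_\MM$. Its class
$$[a_v]\in{\mathbb H}^N\bigl(\ov{\MM},\Omega^\bullet_{\ov{\MM}}(\log\De_\MM)\ot\GG\bigr)$$
does not depend on the slicing.}

\medskip

The type II integrand $\mu$ is the integral over $p$ of the product of a chiral integrand and a conjugate chiral integrand. In the heterotic case the second factor comes from the bosonic string. Slicings determine an integration cycle $\Gamma$ with a projection $\pr:\Gamma\to\MM=\MM_{g,n}$ (see Sec.\ \ref{cycle-sec}). Let $\rho$ be the norm of the canonical section of $\OO(\De_\MM)$ in a smooth hermitian metric. We consider the {\it regularized amplitude}
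$$\cA(\la)=\int_{\MM}\rho^\la\,\pr_*\mu.$$
The factor $\rho^\la$ adds $\la$ to the squared mass of every state propagating through a node. For $J\subset\{1,\ldots,n\}$ put $k_J=\sum_{i\in J}k_i$. Let $\Lambda\subset\C$ be the convex hull of the numbers $-k_J^2$, and let $\kappa=\max\re\Lambda\ge0$.

\bigskip

\noindent
{\bf Theorem B}. {\it In the type II case the integral $\cA(\la)$ converges absolutely for $\re\la>\kappa$. In both the type II and the heterotic case it converges absolutely for $\re\la\gg0$ and extends to a holomorphic function on $\C\setminus(\Lambda+\R_{\le0})$.}

\medskip

For real Minkowski momenta, that is, for $k_i\in\R^9\oplus\ii\R$, the amplitude is thus defined off the ray $(-\infty,\kappa]$. In particular it is defined at $\la=m^2-\ii\epsilon$ for all real $m$ and all $\epsilon>0$. For massless states with imaginary Mandelstam invariants we have $\kappa=0$, and the type II integral converges absolutely for every $\la>0$. Without the cancellation of Theorem A our estimates would require $\re\la>\kappa+1$.

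Finally, we locate the obstruction to removing the regulator from the massless four-point amplitude. Define the {\it bubble locus} $\fB\subset\ov{\MM}$ as the union of the closures of the strata whose dual graph has a vertex of valence at most $2$, legs included. These are the tadpole and self-energy degenerations.

\bigskip

\noindent
{\bf Theorem C}. {\it Consider the type II case with $n=4$, $k_i^2=0$ and $(k_i+k_j)^2\in\ii\R\setminus\{0\}$ for $i\ne j$. Let $\chi$ be a smooth function on $\ov{\MM}$ vanishing near $\fB$. Then for every $g$ the limit
$$\lim_{\la\to0^+}\int_\MM\chi\,\rho^\la\,\pr_*\mu$$
exists. It is independent of $\rho$, and it depends on the slicings only through their restrictions to an arbitrarily small neighborhood of the support of $d\chi$.}

\medskip

We do not prove that the regulator can be removed along $\fB$. That step should require spacetime supersymmetry, which we never use. Thus we fall short of constructing the physical amplitude at $\la=0$, and for $\la\ne0$ the number $\cA(\la)$ depends on $\rho$ and on the slicings. In Proposition \ref{criterion-prop} we give a condition on the classes of Theorem A under which they determine a canonical finite amplitude.

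In genus $1$ the finiteness of the four-graviton amplitude was established by D'Hoker and Phong \cite{DP-box}, who also computed its genus $2$ integrand \cite{DP-two}. For arbitrary genus, the rigorous results known to us about the regularity of the integrand concern smooth supercurves. Deligne's proof of the regularity of the vacuum measure is presented in \cite{FKP-bd}. Donagi \cite{Donagi} and Ott \cite{Ott} construct a regular spinor-valued measure in the presence of Ramond punctures. Near the boundary, \cite{FKP-bd} describes the superperiods where the spin structure has no sections, and the vacuum measure in genus $2$. A computation of the genus $2$ vacuum integral by the same authors is reported in \cite[Sec.\ 5.2.3]{DFS}.

Several of the ideas we use are known. Loop momenta come from the chiral splitting of \cite{DP-split}, and the Gaussian generating function comes from the operator formalism \cite{AGNSV}. Our use of auxiliary points is close to the symplectic reduction in \cite{FKP-per}. The interpretation of the GSO projection as a sum over the sign of the NS gluing parameter is explained by Witten \cite[Sec.\ 6]{W1}. Slicings are a smooth counterpart of vertical integration (see \cite{SW}, \cite{WY}). The contour rotation in Theorem B is the $\ii\epsilon$ prescription of \cite{Berera} and \cite{W2}. The appearance of graph polynomials at the boundary is studied in \cite{Tourkine} and \cite{ABBF}. What we add is a description of the integrand valid at every stable supercurve, and a global way of integrating out the odd moduli in which the tachyon cancels exactly along all boundary strata at once.

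In Section \ref{periods-sec} we collect facts about stable supercurves and their periods. In Section \ref{chiral-sec} we construct the chiral integrand and determine its form near the boundary. Theorems A, B and C are proved in Sections \ref{A-sec}, \ref{B-sec} and \ref{C-sec}. Appendix \ref{estimate-sec} contains an estimate for Gaussian integrals used in the last two of these.

\subsection*{Conventions}
We work over $\C$ in the classical topology, and we write $\ii=\sqrt{-1}$. We describe sections of a super vector bundle by their even points over a varying base, so that the coefficient of an odd basis vector is odd. The bosonic truncation of $U$ is denoted by $U_\bos$ and its ideal by $\NN$. A smooth form with logarithmic poles is a section of the algebra generated by smooth forms and by $\Omega^1_{\ov\MM}(\log\De_\MM)$. We ignore the overall normalization of amplitudes.

\section{Stable supercurves and their periods}\label{periods-sec}

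In this section we state the results of \cite{FKP} that we need, and we describe the behavior of periods near a node.

\subsection{The moduli space}\label{moduli-sec}

For a family of stable supercurves $\pi:X\to U$ let $\om=\om_{X/U}$ be the dualizing sheaf, and let $\de:\OO_X\to\om(\sum R_j)$ be the structure derivation, where $R_j$ are the Ramond punctures. There are standard coordinates $(z,\theta)$ in which $\de$ is given by $[dz|d\theta](\partial_\theta+\theta\partial_z)$ at an ordinary point, and by $z^{-1}[dz|d\theta](\partial_\theta+\theta z\partial_z)$ at a Ramond puncture. At an NS puncture $P_i$ we center them at $P_i$ and write $D_i$ for the divisor $z=0$.

At a Ramond puncture the restriction of $\theta$ to $R_j$ is unique up to $\theta\mapsto\pm\theta+\mathrm{const}$ (see \cite[Sec.\ 7.6]{FKP}). We denote by $\ov\cS$ the finite \'etale cover of $\ov\cS_{g,n_{NS},n_R}$ on which these signs are chosen, and we use only coordinates with the chosen signs.

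The stack $\ov\cS$ is smooth and proper \cite[Thm.\ A]{FKP}. Its points give stable spin curves $(C,L)$, with $\OO_X=\OO_C\oplus L$ and $\om=\om_C\oplus L(-R_\bos)$, where $R=\sum R_j$. The sheaf $L$ is torsion-free with $\chi(L)=n_R/2$, and it carries a pairing $L\ot L\to\om_C(R_\bos)$. By \cite[Thm.\ B]{FKP} there is a canonical isomorphism
\begin{equation}\label{Mumford-eq}
\Ber_1^5\ot\bigotimes_i P_i^*\om\simeq K_{\ov\cS}(2\De_{NS}+\De_R),\qquad \Ber_1=\Ber R\pi_*\om.
\end{equation}

Near a node the universal family has one of the two forms
\begin{align*}
\text{NS:}\quad & z_1z_2=-t^2,\quad z_1\theta_2=t\theta_1,\quad z_2\theta_1=-t\theta_2,\quad\theta_1\theta_2=0,\\
\text{Ramond:}\quad & z_1z_2=t,\ \text{ with one odd coordinate }\theta,
\end{align*}
where $t$ is an equation of the corresponding branch of the normal crossing divisor $\De_{NS}+\De_R$ (see \cite[Sec.\ 3.2, 7.3, 7.4]{FKP}).

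We will use the following charts. Let $B$ be a small polydisc in the deformation space of a stable pointed curve $C$, with coordinates $(q_e,w_j)$, where $q_e$ smooths the node $e$. The preimage of $B$ in $\ov\cS_\bos$ is a disjoint union of quotients $[U_\bos/\Gamma_U]$ by finite groups, one for each point of $\ov\cS$ over $C$ (see \cite{Jarvis}). The corresponding chart $U$ of $\ov\cS$ has even coordinates $(t_e,w_j)$ and odd coordinates $\zeta$, where the $t_e$ are equations of the branches of the boundary. The map $U_\bos\to B$ is given by
\begin{equation}\label{q-t-eq}
q_e=t_e^2\ \text{ for NS nodes},\qquad q_e=t_e\ \text{ for Ramond nodes}.
\end{equation}
We use the same formulas to view $q_e$ as a function on $U$. At the node $e$ the product $z_1z_2$ is $q_e$ times a unit on $U$.

\subsection{Markings}\label{markings-sec}

A {\it marking} of a smooth pointed curve consists of $g$ disjoint one-holed tori avoiding the marked points, a symplectic pair of loops $A_I,B_I$ in each of them, and arcs $c_i$ that join a base point to the marked points outside the tori. Let $o_i$ be a small loop around the $i$th point. Homology is always taken in the punctured curve.

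Every system of classes lifting a symplectic basis of the closed curve comes from a marking. Hence, by the standard generators of $\mathrm{Sp}(2g,\Z)$, any two markings are connected by moves of the following two kinds.
\begin{itemize}
\item[(M1)] The subgroup spanned by the $A_I$ is preserved. Then $A'=\alpha A$ with $\alpha\in\mathrm{GL}(g,\Z)$. Modulo the classes $A_I$ and $o_i$ we have $B'={}^t\alpha^{-1}B$ and $c'_i-c'_j=c_i-c_j$, since in each case the difference has zero intersection with all the $A_I$.
\item[(M2)] The pair $(A_1,B_1)$ is replaced by $(B_1,-A_1)$, and the rest is unchanged.
\end{itemize}

A marking of the smooth fibers over $B$ is called {\it adapted} if each vanishing cycle $\gamma_e$ is an integral combination of the $A_I$ and the $o_i$. Adapted markings exist, because the $\gamma_e$ span an isotropic subgroup. For an adapted marking $\gamma_e\cdot A_I=0$, so $A_I$ is homologous to a cycle that avoids the necks.

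\subsection{Periods near a node}

Away from the nodes and the punctures, $\de$ is surjective with kernel $\pi^{-1}\OO_U$. Thus a meromorphic section $\varphi$ of $\om$ has a multivalued primitive, and it has periods. We set
$$p_I=\frac1{2\pi\ii}\oint_{A_I}\varphi,\qquad b_I=\oint_{B_I}\varphi,\qquad\ell_e=\frac1{2\pi\ii}\oint_{\gamma_e}\varphi,$$
where $\gamma_e$ is oriented as a circle in $z_1$. For an adapted marking the $p_I$ are holomorphic on $U$, and $\ell_e$ is an integral combination of the $p_I$ and the residues of $\varphi$.

\begin{lemma}\label{neck-lem}
Assume that $\varphi$ is regular near the nodes. Then the increment of its primitive along a path $c$ is the sum of $\sum_e(\gamma_e\cdot c)\,\ell_e\log q_e$ and a holomorphic function on $U$.
\end{lemma}

\begin{proof}
Near an NS node, $\om$ has a topological basis over $\OO_U$ consisting of $s_0$, $z_a^js_a$ and $z_a^j\theta_as_a$, where $a=1,2$ and $j\ge0$ (see \cite[Sec.\ 6.2]{FKP}). These are the images under $\de$ of $\log z_1$, $z_a^j\theta_a$ and $z_a^{j+1}/(j+1)$, respectively. Near a Ramond node, $\om$ is freely generated by $\de\theta$, so it has a topological basis consisting of $\de\log z_1$, $\de\theta$, $\de(z_a^j)$ and $\de(z_a^j\theta)$, where $j\ge1$.

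In both cases termwise integration gives $\varphi=\ell_e\,\de\log z_1+\de h$, with $h$ holomorphic near the node. Along a path crossing the neck from $|z_1|=\mathrm{const}$ to $|z_2|=\mathrm{const}$, the function $\log z_1$ changes by $\log q_e$ plus a holomorphic function.
\end{proof}

\section{The chiral integrand}\label{chiral-sec}

In this section we construct the correlators of ten free superfields on a stable supercurve. They are Taylor coefficients of a Gaussian, integrated over finitely many odd variables that account for the sections of the spin structure.

\subsection{Expansions at the punctures}

We work on a chart $U$ with an adapted marking. Fix $m\ge1$, standard coordinates at the punctures, and a finite set $Q$ of {\it auxiliary} NS points in the smooth locus, also with standard coordinates. Set
$$H=m\Bigl(\sum D_i+\sum R_j\Bigr)+\sum_{a\in Q}D_a,\qquad E=\pi_*\om(H).$$

Let $\KK$ be the space of tuples $f=(f_a)$, indexed by the punctures and the auxiliary points, such that $f_a$ is the sum of $r_a\log z_a$ and a Laurent series in $(z_a,\theta_a)$, and the poles of $\de f_a$ are bounded by $H$. If $f$ has no logarithms, we put
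$$(f,f')=\sum_a\Res\,f_a\,\de f'_a.$$
This pairing is skew-symmetric when neither argument has logarithms.

We define a decomposition $\KK=\KK^-\oplus\KK^+$. At each point we place $\log z$ and the monomials $z^j,\theta z^j$ with $j<0$ in $\KK^-$, and those with $j\ge0$ in $\KK^+$, with two exceptions.
\begin{itemize}
\item We divide the Ramond punctures into pairs once and for all. For each pair $(a,b)$ we place $\theta_a+\ii\theta_b$ in $\KK^-$ and $\theta_a-\ii\theta_b$ in $\KK^+$.
\item At an auxiliary point we place $\theta$ in $\KK^-$ and $\theta/z$ in $\KK^+$.
\end{itemize}
One checks on monomials that both summands are isotropic. Let $\KK_0^-\subset\KK^-$ be given by $\sum r_a=0$.

A section $\varphi$ of $E$ has a primitive $f=f^-+f^+\in\KK$, where $f^-\in\KK^-_0$ does not depend on the constants of integration. We say that $Q$ is {\it admissible} if $R^1\pi_*\om(H)=0$ and the map
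\begin{equation}\label{data-eq}
E\to\OO_U^g\oplus\KK_0^-:\ \varphi\mapsto(p,f^-)
\end{equation}
is an isomorphism.

\begin{lemma}\label{admissible-lem}
Near any point of $\ov\cS$, every set of auxiliary points can be enlarged to an admissible one. Admissibility does not depend on the adapted marking.
\end{lemma}

\begin{proof}
The target of \eqref{data-eq} has rank $(g-1+\deg H\,|\,\deg H-n_R/2)$, which is the Euler characteristic of $\om(H)$ on a fiber. By the base change theorem it is therefore enough to achieve injectivity on the central fiber $(C,L)$.

An even element of the kernel is a section of $\om_C$ with zero $A$-periods. It has no residues at the nodes, since the marking is adapted. So it is a holomorphic differential on the normalization whose periods vanish on a Lagrangian subgroup, and hence it is zero.

The odd part $W$ of the kernel consists of the meromorphic sections of $L$ whose expansion lies in $\KK^+$. It does not involve the marking. Choose new smooth points $y_a$ such that the evaluation map $W\to\bigoplus L|_{y_a}$ is an isomorphism, and add them to $Q$. Let $\psi$ lie in the new kernel, and let $\alpha_a$ be its polar coefficient at $y_a$. For $\psi_0\in W$ we apply the residue theorem to $\psi\psi_0$. The contributions of the old points add up to zero, because $\KK^+$ is isotropic. Hence $\sum\alpha_a\psi_0(y_a)=0$ for all $\psi_0\in W$, and so all $\alpha_a$ vanish. Then $\psi$ is an element of $W$ vanishing at the $y_a$, and therefore $\psi=0$.
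\end{proof}

Assume that $Q$ is admissible. Then $R\pi_*\om$ is represented by the complex $[E\to\Pol]$, where $\Pol=\pi_*(\om(H)/\om)$. The monomials give a basis of $\Pol$ and, through \eqref{data-eq}, a basis of $E$. Thus we get a generator
$$\tau\in\Ber_1.$$
To fix its sign, we cancel the monomials common to the two bases, match $\theta_a$ with $\theta_a/z_a$ for $a\in Q$, and keep the remaining vectors in a fixed order.

\subsection{The generating function}

Consider the sections $\varphi$ of $E\ot V$ with residues $k_i$ at the punctures and with zero residues at the auxiliary points. They are parametrized by the {\it loop momenta} $p\in V^g$, by the part $u$ of $f^-$ at the punctures that has no logarithms, and by the coefficients $\beta_a$ of $\theta_a$ for $a\in Q$. We fix the constant terms of $f$ at the punctures by continuing one primitive along the arcs $c_i$, and we set
\begin{equation}\label{S-eq}
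S(p,u,\beta)=\frac12\Bigl(\sum_Ip_I\cdot b_I+(f^+,f^-)\Bigr).
\end{equation}
Here the vector indices are contracted using the form on $V$. This is a polynomial of degree at most $2$. It does not depend on the primitive, since $\sum k_i=0$. A change of the branch of $\log z_i$ changes $S$ by a multiple of $\pi\ii k_i^2$, so it does not affect $e^S$.

\begin{lemma}\label{S-lem}
(i) For a fixed supercurve one has $dS=\sum_Ib_I\cdot dp_I+(f^+,df^-)$.

\noindent
(ii) The coefficients of the polynomial $S-\frac12\sum_e\ell_e^2\log q_e$ are holomorphic on $U$.
\end{lemma}

\begin{proof}
(i) A variation $\varphi'$ of $\varphi$ has no residues, so its primitive $f'$ is single-valued on the surface cut along the $A_I$ and $B_I$. The residue theorem for $f'\varphi$ gives the bilinear relation
$$\sum_I(p'_I\cdot b_I-b'_I\cdot p_I)=(f',f)=(f'^+,f^-)-(f^+,f'^-),$$
where the second equality uses isotropy and skew-symmetry. Substituting this in the derivative of \eqref{S-eq}, we get $\sum p'_I\cdot b_I+(f^+,f'^-)$.

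\noindent
(ii) Only the $b_I$ and the constant terms of $f$ can fail to be holomorphic. By Lemma \ref{neck-lem}, the coefficient of $\log q_e$ in $S$ is
$$\tfrac12\,\ell_e\cdot\Bigl(\sum_I(\gamma_e\cdot B_I)p_I+\sum_i(\gamma_e\cdot c_i)k_i\Bigr).$$
The bracket is equal to $\ell_e$, because $\gamma_e=\sum(\gamma_e\cdot B_I)A_I+\sum(\gamma_e\cdot c_i)o_i$.
\end{proof}

Normalize the Berezin measure on $\Pi V$ by $\iint e^{\beta\cdot\beta'}d\beta\,d\beta'=1$. This determines it up to a sign, which is the choice of chirality. For an invertible skew-symmetric matrix $C$ we then have
\begin{equation}\label{Pfaffian-eq}
\int\exp\Bigl(\frac12\sum C_{ab}\,\beta_a\cdot\beta_b\Bigr)\prod d\beta_a=\operatorname{Pf}(C)^{10}=\det(C)^5.
\end{equation}
We define the generating function of the correlators by
$$G(p,u)=\tau^5\int e^{S(p,u,\beta)}\prod_{a\in Q}d\beta_a.$$
It is compatible with increasing $m$.

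\begin{prop}\label{G-prop}
(i) The function $G$ depends neither on $Q$ nor on the coordinates at the auxiliary points.

\noindent
(ii) Under a change of marking, $G$ is replaced by $\sT G$, where $\sT$ is an operator on functions of $p$ that does not depend on the supercurve. For a move (M1) it is, up to a sign, the multiplication by $e^{\pi\ii h(p,k)}$, with $h$ an integral quadratic form, followed by the substitution $p'=\alpha p$. For the move (M2) it is $-\ii$ times the Fourier transform in $p_1\in\R^{10}$.
\end{prop}

\begin{proof}
It is enough to work near a smooth supercurve.

\noindent
(i) Given two admissible sets, we can find a third one disjoint from both. By Lemma \ref{admissible-lem}, a disjoint union of two admissible sets is contained in an admissible set. So it suffices to compare admissible sets $Q\subset Q'$.

Let $\alpha$ and $\beta'$ be the coefficients of $\theta/z$ and of $\theta$ at the points of $Q'\setminus Q$. Since $Q$ is admissible, we get a second coordinate system on the bundle $E'$ by replacing $\beta'$ with $\alpha$. Thus $\alpha=C\beta'+\ldots$, where $C$ is invertible and the omitted terms do not involve $\beta'$. As these coordinates are odd, we have $\tau'=\det(C)^{-1}\tau$.

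By Lemma \ref{S-lem}(i), $\partial S'/\partial\beta'=\pm\alpha$. Hence the Hessian of $S'$ in $\beta'$ is $\pm C$, and the critical point is given by $\alpha=0$. At this point the new terms in \eqref{S-eq} vanish, so $S'=S$. Completing the square and using \eqref{Pfaffian-eq}, we get $\int e^{S'}d\beta'=\det(C)^5e^S$, as required.

\noindent
(ii) For (M1) we have $\tau'=\pm\tau$, and the description of the move shows that $S'=S+\pi\ii h(p,k)$.

For (M2) we have $p'_1=b_1/2\pi\ii$ and $S'=S-2\pi\ii\,p_1\cdot p'_1$. Since $\partial S/\partial p_1=b_1$, this means that $S'$ is the critical value of $S-2\pi\ii\,p_1\cdot p'_1$ with respect to $p_1$. Set $\Omega=\partial p'_1/\partial p_1$. Modulo nilpotents this is a diagonal entry of the period matrix of the underlying curve, so it has positive imaginary part. Therefore
$$\int_{\R^{10}}e^{S-2\pi\ii\,p_1\cdot p'_1}dp_1=(-\ii\Omega)^{-5}e^{S'},\qquad\tau'=\Omega^{-1}\tau,$$
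and the assertion follows.
\end{proof}

\subsection{The sheaf $\GG$}\label{G-sheaf-sec}

Formula \eqref{S-eq} also applies to ordinary differentials with simple poles on the curves over $B$. It gives a function $S_0(p)$ such that $S_0-\frac12\sum\ell_e^2\log q_e$ is holomorphic on $B$. We set
$$\GG|_B=\OO_B[p]\cdot e^{S_0}.$$
A change of the coordinates at the marked points multiplies $e^{S_0}$ by a unit, so it does not change this sheaf of functions of $p$. Differentiation along $B$ is a flat logarithmic connection on it.

\begin{lemma}
The operators $\sT$ glue these sheaves into a sheaf $\GG$ on $\ov\MM$ with a flat logarithmic connection.
\end{lemma}

\begin{proof}
Let $\tau_0$ be the wedge product of the normalized differentials. As in Proposition \ref{G-prop}(ii), we have $\sT(e^{S_0})=(\tau'_0/\tau_0)^5e^{S'_0}$. Attach to the cycles $A_I$, $B_I$, $o_i$ the operators $2\pi\ii p_I$, $\partial/\partial p_I$, $2\pi\ii k_i$, and extend this by linearity to a map $c\mapsto\hat c$. By Lemma \ref{S-lem}(i), we have $\hat c\,e^{S_0}=(\oint_c\varphi)e^{S_0}$, and both kinds of moves intertwine the operators $\hat c$. Since these operators generate $\OO[p]e^{S_0}$ from $e^{S_0}$, the map $\sT$ depends only on the two markings and not on the sequence of moves.

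Suppose that both markings are adapted. Then $\tau_0'/\tau_0$ is a unit on $B$. The periods along the $A'_I$ are holomorphic on $B$, so the operators $\hat A'_I$ preserve $\OO_B[p]e^{S_0}$. The same holds with the two markings exchanged. Thus $\sT$ identifies the two sheaves over all of $B$. It is horizontal because it does not depend on the point of $B$.
\end{proof}

\subsection{Physical states}

Consider a change of standard coordinates at the punctures. It preserves $\KK^+$. It also preserves $\tau$: the part of $\KK/\KK^+$ coming from the punctures is a quotient of the corresponding part of $\Pol$, and the kernel has the invariant basis $\theta_a-\ii\theta_b$.

The new polar part of $f$ is $f^-+h$, where $h\in\KK^+$ is a linear function of $f^-$. Hence the new variable $u'$ is an affine function of $u$, and the isotropy of $\KK^+$ gives
\begin{equation}\label{action-eq}
G'(p,u')=e^{-(h,f^-)/2}\,G(p,u).
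\end{equation}
This formula defines an action of the coordinate changes on functions of $u$. It involves only the momenta $k_i$, and not the supercurve.

\begin{definition}
A {\it system of physical states} is a functional $v$ on functions of $u$, given by a finite linear combination of derivatives at $u=0$, such that $v(F)\cdot\bigotimes_iP_i^*[dz_i|d\theta_i]$ is invariant under the action \eqref{action-eq} for every function $F$. The {\it chiral integrand} $\si_v$ is the image of $v(G)\cdot\bigotimes_iP_i^*[dz_i|d\theta_i]$ under \eqref{Mumford-eq}.
\end{definition}

The space of all such derivatives, for all $m$, is the tensor product of the Fock spaces at the punctures. The invariance condition is the geometric form of the usual requirement that the states be superconformal primaries on the mass shell.

\begin{example}
Assume that $n_R=0$ and $m=1$, so that $u_i=\theta_i\alpha_i/z_i$. Let $\varepsilon_i\in V$, and assume that $k_i^2=\varepsilon_i\cdot k_i=0$. A coordinate change multiplies $\alpha_i$ and $P_i^*[dz_i|d\theta_i]$ by the same factor, and the exponent in \eqref{action-eq} is a linear combination of the $k_i^2$ and the $k_i\cdot\alpha_i$. Hence $v=\prod_i\varepsilon_i\cdot\partial/\partial\alpha_i$ is a system of physical states. It describes the massless vertex operators $\varepsilon_i\cdot DX\,e^{k_i\cdot X}$.

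Where $H^0(C,L)=0$ we can take $Q=\emptyset$. Then $\tau$ is the wedge product of the normalized superdifferentials, and the quadratic part of $S$ in $p$ is $\pi\ii\sum\Omega_{IJ}\,p_I\cdot p_J$, where $\Omega$ is the superperiod matrix. Thus $v(G)$ is the chiral amplitude of \cite{DP-split}.
\end{example}

Let $\xi=(\log t_e,w_j)$ denote the logarithmic even coordinates on a chart $U$.

\begin{prop}\label{local-form-prop}
Near every point of $\ov\cS$ one has
$$\si_v=\Bigl(\prod_{e\ NS}t_e^{-1}\Bigr)\,F(t,w,\zeta;p)\,e^{S_0(q,w;p)}\,[d\xi|d\zeta],$$
where $F$ is a polynomial in $p$ with holomorphic coefficients.
\end{prop}

\begin{proof}
Choose standard coordinates at the punctures that extend the coordinates used to define $S_0$. By Lemma \ref{S-lem}(ii), the polynomial $S-S_0$ has holomorphic coefficients. Its value at $u=\beta=0$ vanishes on $U_\bos$, so it is nilpotent. Hence every Taylor coefficient of $e^{S-S_0}$ in $(u,\beta)$ is a polynomial in $p$ with holomorphic coefficients. Since $\tau$ generates $\Ber_1$, the assertion follows from \eqref{Mumford-eq}.
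\end{proof}

\section{Proof of Theorem A}\label{A-sec}

We will integrate over slices that are holomorphic in the odd variables but vary only smoothly with the base point. It is important that the smoothness is measured in terms of $q_e$ rather than $t_e$.

\subsection{Slicings}\label{slicing-sec}

Let $\EE$ be the sheaf of rings on $\ov\cS_\bos$ generated by the holomorphic functions and by the pull-backs of smooth functions on $\ov\MM$. By \eqref{q-t-eq}, on a chart we have
\begin{equation}\label{E-eq}
\EE(U_\bos)=\bigoplus_{F}C^\infty(B)\cdot t^F,\qquad t^F=\prod_{e\in F}t_e,
\end{equation}
where $F$ runs over the sets of NS nodes.

\begin{definition}
A {\it slicing} of $\ov\cS$ is a family of purely odd submanifolds $Z_y$, passing through the points $y$ of $\ov\cS_\bos$, which is given in each chart by equations
\begin{equation}\label{slice-eq}
t_e=t_e(y)\exp\nu_e(y,\zeta),\qquad w_j=w_j(y)+\nu_j(y,\zeta).
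\end{equation}
Here $\nu_e$ and $\nu_j$ are even polynomials in $\zeta$, without constant term and with coefficients in $\EE$.
\end{definition}

We abbreviate \eqref{slice-eq} as $\xi=\xi(y)+\nu$. This shape of the equations does not depend on the chart. Indeed, a coordinate change is holomorphic and multiplies each $t_e$ by a unit. We substitute \eqref{slice-eq} into it, expand in the nilpotent quantities $\nu$, and express $\zeta$ through the new odd coordinates. These operations involve only polynomials in the coefficients of $\nu$ over the holomorphic functions of $y$.

\begin{lemma}\label{slicing-lem}
Slicings exist, and any two of them are connected by a smooth family of slicings. If the two slicings agree near a closed subset of $\ov\MM$, then the family can be chosen constant near this subset.
\end{lemma}

\begin{proof}
We construct the functions $\nu$ by induction on the degree in $\zeta$. Suppose that they are defined globally in degrees less than $2j$. Locally the terms of degree $2j$ can be chosen freely. The difference of two choices transforms under coordinate changes as a section of
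$$\EE\ot\TT_{\ov\cS_\bos}\bigl(-\log(\De_{NS}+\De_R)\bigr)\ot\textstyle\bigwedge^{2j}(\NN/\NN^2).$$
Thus the local choices form an affine space over this sheaf, which is a module over the smooth functions on $\ov\MM$. We average them over the finite groups of the charts, and patch them using a partition of unity on $\ov\MM$.

For the remaining assertions we apply the same argument over $\ov\MM\times[0,1]$. At each step we use the prescribed local choice near the closed set over which the family is already given.
\end{proof}

\subsection{Integration over the slices}

Fix a slicing. On a chart $U$ write $\si_v=s(\xi,\zeta;p)[d\xi|d\zeta]$, and define an $N$-form on the complement of the boundary in $U_\bos$ by
\begin{equation}\label{a-eq}
a_U=\int s(\xi+\nu,\zeta;p)\bigwedge_{j=1}^Nd(\xi_j+\nu_j)\ d\zeta.
\end{equation}
Here $d$ is the full de Rham differential in $y$, at fixed $\zeta$.

\begin{lemma}\label{closed-lem}
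The form $a_U$ is closed and does not depend on the coordinates.
\end{lemma}

\begin{proof}
For fixed $\zeta$ the integrand is the pull-back of a holomorphic form of top degree, so it is closed.

Consider a smooth map from an open subset of $\R^N$ to $U_\bos$. The slices over it form a supermanifold with a map to $U$. The odd-odd block of the Jacobian matrix of this map is invertible. Hence its Berezinian is defined and obeys the chain rule, so that $\si_v$ has an intrinsic pull-back. If we use $\zeta$ as the coordinates on the slices, this Berezinian is $\det(\partial(\xi+\nu)/\partial y)$. Thus the pull-back of $a_U$ is the fiber integral of the pull-back of $\si_v$. Since an $N$-form is determined by all such pull-backs, $a_U$ is intrinsic.
\end{proof}

We define the sum over spin structures by
$$a_v=\sum_U|\Gamma_U|^{-1}\operatorname{Tr}_{U_\bos/B}(a_U).$$
The operators $\sT$ act only on $p$, so they commute with all these operations. Thus the local forms are compatible with the gluing of Sec.\ \ref{G-sheaf-sec}.

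\begin{proof}[Proof of Theorem A]
We substitute Proposition \ref{local-form-prop} in \eqref{a-eq} and expand in $\nu$. All derivatives of $F$ with respect to $\xi$, and all derivatives of $S_0$ of positive order, are polynomials in $p$ with holomorphic coefficients. For $h\in C^\infty(B)$ and a set $F$ of NS nodes we have
$$d(h\,t^F)=t^F\Bigl(dh+\frac h2\sum_{e\in F}\frac{dq_e}{q_e}\Bigr).$$
Using \eqref{E-eq}, we conclude that
$$a_U=\Bigl(\prod_{e\ NS}t_e^{-1}\Bigr)\sum_Ft^F\,a_F,$$
where the $a_F$ are smooth forms on $B$ with logarithmic poles and with values in $\GG$.

The trace is the sum over all sign changes $t_e\mapsto\pm t_e$ at the NS nodes. It annihilates every term except the one in which $F$ is the set of all NS nodes, and in that term the factors $t_e$ cancel. Hence $a_v$ is a smooth form with logarithmic poles. It is closed by Lemma \ref{closed-lem}. Such forms give a fine resolution of $\Omega^\bullet_{\ov\MM}(\log\De_\MM)\ot\GG$, so $a_v$ defines a hypercohomology class.

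Given two slicings, connect them by a family as in Lemma \ref{slicing-lem} and apply the same construction on $\ov\MM\times[0,1]$. We get a closed form, and by integrating it over $[0,1]$ we obtain
\begin{equation}\label{homotopy-eq}
a_v-a'_v=d\eta.
\end{equation}
Here $\eta$ is a smooth $\GG$-valued form with logarithmic poles, which vanishes wherever the family is constant.
\end{proof}

\section{Regularized amplitudes}\label{B-sec}

In this section we combine the two chiral halves and prove Theorem B.

\subsection{The integration cycle}\label{cycle-sec}

In the type II case, choose a second division of the punctures into NS and Ramond ones, with moduli space $\cS'$, and a system of physical states $v'$ with the conjugate momenta $\ov k_i$. For real $p$ set $\wt\si=\ov{\si_{v'}}$. The {\it type II integrand} is
\begin{equation}\label{mu-eq}
\mu=\int_{\R^{10g}}\si_v\boxtimes\wt\si\ dp.
\end{equation}
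It is a holomorphic section of the Berezinian on the product of $\cS$ with the complex conjugate of $\cS'$. It is defined near the {\it quasidiagonal}, the locus where the two underlying pointed curves coincide, and we use the same marking in both factors.

The section $\mu$ does not depend on this marking. Indeed, the factors $e^{\pi\ii h}$ of Proposition \ref{G-prop}(ii) cancel in the product, and the Fourier transform is unitary. When $Q=\emptyset$, the integral over $p$ produces the factor $\det(\Omega-\wt\Omega)^{-5}$ of the superstring measure of \cite{FKP-per}.

In the {\it heterotic} case the second factor of the product is the conjugate of $\MM$. For $\wt\si$ we allow the conjugate of any holomorphic $N$-form with values in $\GG$ (for the momenta $\ov k_i$) that has poles of finite order along $\De_\MM$. The bosonic half of the heterotic string is such a form, with double poles. The integrand is again defined by \eqref{mu-eq}.

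Choose slicings $(Z_y)$ and $(Z'_{y'})$ for the two factors. In the heterotic case the $Z'_{y'}$ are points. The {\it integration cycle} $\Gamma$ is the family of products of $Z_y$ with the conjugate of $Z'_{y'}$, where $(y,y')$ runs over the quasidiagonal. It has the full odd dimension and its reduced space is the quasidiagonal, which are the properties required in \cite{W1}. Let $\pr:\Gamma\to\MM$ be the projection.

Let $\wt a$ denote $\ov{a_{v'}}$ in the type II case and $\wt\si$ in the heterotic case. We write $\lan\,\cdot\,\ran$ for the integral over $p\in\R^{10g}$.

\begin{lemma}\label{factor-lem}
One has $\pr_*\mu=\pm\lan a_v\wedge\wt a\ran$.
\end{lemma}

\begin{proof}
In coordinates the cycle is parametrized by $(\xi+\nu,\zeta,\ov\xi+\wt\nu,\wt\zeta)$. Hence $[d\xi|d\zeta]\boxtimes[d\ov\xi|d\wt\zeta]$ restricts to
$$\bigwedge d(\xi_j+\nu_j)\wedge\bigwedge d(\ov\xi_j+\wt\nu_j)\ d\zeta\,d\wt\zeta,$$
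up to a sign depending only on the dimensions. Here $\nu$ involves only $\zeta$ and $\wt\nu$ involves only $\wt\zeta$, so the Berezin integral factors. So does the sum over the two independent spin structures.
\end{proof}

\subsection{The integrand in a chart}\label{chart-sec}

Consider a chart $B$ with an adapted marking, and set $T_e=-\log|q_e|$. The product of the two Gaussians in $a_v\wedge\wt a$ is $e^{-\Theta}$, where
\begin{equation}\label{Theta-eq}
\Theta=\sum_eT_e\ell_e^2+\Theta_0(p,k;q,w)
\end{equation}
and $\Theta_0$ is a quadratic form in $(p,k)$ whose coefficients are real and smooth on $B$. As $p$ varies, $(\ell_e)$ runs over all flows on the dual graph with sources $k_i$. We write $\ell_e^0(p)$ for the value of $\ell_e$ at $k=0$.

At the center of $B$, the form $\Theta_0(p,0)$ is positive definite on the common kernel of the $\ell_e^0$. Indeed, let $p\neq0$ be a real vector in this kernel. On a smooth fiber, the Riemann bilinear relations show that $\Theta_0(p,0)$ is a fixed positive multiple of the squared $L^2$-norm of $\varphi$. This norm is bounded below by the norm over the complement of the necks, which has a positive limit at the center. Therefore, after shrinking $B$ to a region $|q_e|\le e^{-T_*}$, we can apply Lemma \ref{Gauss-lem} of the Appendix.

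Using a partition of unity on the compact space $\ov\MM$, Theorem A and Lemma \ref{factor-lem}, we write $\cA(\la)$ as a finite sum of integrals
\begin{equation}\label{local-integral-eq}
\int\prod_e\bigl(e^{-\la T_e}\,\ov q_e^{\,-d_0}\bigr)\,\Phi(q,w,T)\prod_edT_e\,d\arg q_e\ dw\,d\ov w,
\qquad\Phi=\lan P\,e^{-\Theta}\ran.
\end{equation}
Here $d_0=0$ in the type II case, and $d_0\ge0$ is an integer in the heterotic case. The function $P$ is a polynomial in $p$ whose coefficients are smooth in $(q,w)$ and entire in $\la$.

Formula \eqref{Theta-eq} allows us to regard $q$ and $T$ as independent variables in $\Phi$. Then $\Phi$ is holomorphic in $T$ for $\re T_e\ge T_*$. Its derivatives in $q$ and $\ov q$ have the same form as $\Phi$, with other polynomials $P$.

\subsection{Proof of Theorem B}

Lemma \ref{Gauss-lem} with $\vartheta=0$ and $E_2=\emptyset$ gives $|\Phi|\le Ce^{\kappa\sum T_e}$. Thus \eqref{local-integral-eq} converges absolutely for $\re\la>\kappa+d_0$. This proves both assertions about convergence.

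For $|\vartheta|<\pi/2$ consider the half-plane
$$\Pi_\vartheta=\{\la:\ \re(e^{\ii\vartheta}\la)>\kappa_\vartheta\},\qquad\kappa_\vartheta=\max_{s\in\Lambda}\re(e^{\ii\vartheta}s).$$
These half-planes cover the complement of the closed convex set $\Lambda+\R_{\le0}$. Any two of them meet in a convex set that contains all large real $\la$. So it is enough to continue \eqref{local-integral-eq} to each $\Pi_\vartheta$.

Fix $\vartheta$ and a large integer $M$. For every $e$ we split $\Phi$ into its Taylor polynomial of degree less than $M$ in $(q_e,\ov q_e)$, taken at fixed $T$, and the remainder. We get a sum over the partitions $E_1\sqcup E_2$ of the set of nodes, where the polynomial is taken for $e\in E_1$ and the remainder for $e\in E_2$. The summand is a finite sum of terms
$$\prod_{e\in E_1}q_e^{j_e}\,\ov q_e^{\,j'_e}\cdot\Phi',$$
where $\Phi'$ does not involve the $q_e$ with $e\in E_1$. Moreover, $\Phi'$ is bounded by $\prod_{e\in E_2}|q_e|^M$ times the suprema of finitely many derivatives of $\Phi$.

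Integration over $\arg q_e$ for $e\in E_1$ leaves only the terms with $j'_e=j_e+d_0$. In these terms the powers of $q_e$ and $\ov q_e$ in \eqref{local-integral-eq} combine to $e^{-2j_eT_e}$, with $j_e\ge0$. This is how the logarithmic poles of $a_v$ remove the tachyon of the other chiral half.

Now write $T_e=T_*+r\,y_e$ for $e\in E_1$, where $r>0$ and $(y_e)$ lies in the standard simplex. The integrand is holomorphic in $r$. For large real $\la$, Lemma \ref{Gauss-lem} shows that it decays exponentially in the sector $|\arg r|\le|\vartheta|$. So we can rotate the ray of integration, and then
$$T_e=T_*+e^{\ii\vartheta}x_e\ \ (e\in E_1),\qquad T_e=T_*+x_e\ \ (e\in E_2),\qquad x_e>0.$$
By the same lemma, the rotated integrand is bounded, locally uniformly in $\la$, by a constant times
$$\exp\Bigl(-\bigl(\re(e^{\ii\vartheta}\la)-\kappa_\vartheta\bigr)\sum_{E_1}x_e-\bigl(\re\la+M-d_0-C'\bigr)\sum_{E_2}x_e\Bigr).$$
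Hence the rotated integral is holomorphic on $\Pi_\vartheta\cap\{\re\la>C'+d_0-M\}$. Since $C'$ does not depend on $M$, this gives the continuation to all of $\Pi_\vartheta$. \qed

\section{Removing the regulator}\label{C-sec}

In this section we keep the assumptions of Theorem C. In particular, all the numbers $k_J^2$ are imaginary, so $\kappa=0$.

\subsection{Power counting}

For a chart $B$ and positive numbers $x_e$, let $Y(x)$ be the matrix of the quadratic form $|p|^2+\sum x_e\ell_e^0(p)^2$ on $\R^g$. It does not involve the separating nodes, since $\ell_e^0=0$ for these. The next lemma is the usual infrared power counting, in ten dimensions.

\begin{lemma}\label{power-lem}
Assume that the center of $B$ is not in $\fB$. Then $\det Y(x)^{-5}$ is integrable with respect to the variables $x_e$ of the nonseparating nodes. There is at most one separating node, and it has two marked points on each side.
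\end{lemma}

\begin{proof}
By assumption, in every contraction of the dual graph all vertices have valence at least $3$. Contracting the nonseparating edges, we get a tree with four legs, and the second assertion follows.

Consider the sector $x_1\ge\ldots\ge x_r$ for some numbering of the nonseparating edges. Contract all edges except the first $j$, and let $h_j\ge1$ be the first Betti number of the resulting graph. This graph has $j-h_j+1$ vertices, so $2j+4\ge3(j-h_j+1)$. Hence
\begin{equation}\label{count-eq}
j\le3h_j+1<5h_j.
\end{equation}

The number $h_j$ is also the rank of the system $\ell_1^0,\ldots,\ell_j^0$. With $h_0=0$, the Cauchy--Binet formula gives
$$\det Y(x)\ge c\prod_j(1+x_j)^{h_j-h_{j-1}}$$
for some $c>0$. Substitute $1+x_j=y_jy_{j+1}\cdots y_r$, where $y_j\ge1$. Then the integral over the sector is bounded by a multiple of $\prod_j\int_1^\infty y_j^{\,j-5h_j-1}dy_j$, which is finite by \eqref{count-eq}.
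\end{proof}

\begin{lemma}\label{limit-lem}
Assume that the center of $B$ is not in $\fB$. Then every integral of the form \eqref{local-integral-eq} with $d_0=0$ has a limit as $\la\to0^+$. The limit depends only on the value of $P$ at $\la=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{Gauss-lem}, the function $\Phi$ and its first derivatives in $q,\ov q$ are $O(\det Y(x)^{-5})$, where $x_e=T_e-T_*$. If there is no separating node, we conclude by Lemma \ref{power-lem} and dominated convergence.

Otherwise let $e$ be the separating node, so that $\ell_e=k_J$ with $|J|=2$. The function $\Phi$ depends on $T_e$ only through the factor $e^{-T_ek_J^2}$. The difference $\Phi-\Phi|_{q_e=0}$ is $O(e^{-T_e}\det Y(x)^{-5})$, so dominated convergence applies to it. In the term $\Phi|_{q_e=0}$ we first integrate over $T_e$. This gives the factor
$$\frac{e^{-T_*(\la+k_J^2)}}{\la+k_J^2},$$
which is continuous at $\la=0$ because $k_J^2\ne0$. The remaining integral converges absolutely.
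\end{proof}

\subsection{Proof of Theorem C}

The support of $\chi$ is covered by charts with centers outside $\fB$, so the limit exists by Lemma \ref{limit-lem}. A change of $\rho$ multiplies $P$ by $e^{\la h}$ with $h$ smooth, and this does not affect the limit.

Suppose that two slicings of the first factor agree near the support of $d\chi$. By Lemma \ref{slicing-lem}, we can choose the form $\eta$ in \eqref{homotopy-eq} so that $d\chi\wedge\eta=0$. For $\la>0$ all the forms below decay exponentially in the $T_e$, so Stokes' theorem gives
\begin{equation}\label{Stokes-eq}
\int\chi\rho^\la\lan d\eta\wedge\wt a\ran=-\la\int\chi\rho^\la\,d\log\rho\wedge\lan\eta\wedge\wt a\ran.
\end{equation}
The form $d\log\rho$ is the sum of $-\sum dT_e$ and a smooth form. Hence the integral on the right is again a sum of integrals \eqref{local-integral-eq}, and it is bounded as $\la\to0^+$ by Lemma \ref{limit-lem}. Thus the left-hand side tends to zero. The second slicing is treated in the same way. \qed

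\subsection{The bubble locus}

The same argument gives a holomorphic condition under which the classes of Theorem A have a canonical pairing.

\begin{prop}\label{criterion-prop}
Assume that $[a_v]$ and $[a_{v'}]$ restrict to zero on a neighborhood of $\fB$. Then they have representatives $a_1$ and $a'_1$ vanishing near $\fB$. The limit
$$\lim_{\la\to0^+}\int_\MM\rho^\la\lan a_1\wedge\ov{a'_1}\ran$$
exists and depends only on $v$ and $v'$.
\end{prop}

\begin{proof}
Write $a_v=d\eta$ near $\fB$, and subtract from $a_v$ the differential of $\eta$ multiplied by a cutoff function. Do the same for $a_{v'}$. The limit exists and is independent of $\rho$ by Lemma \ref{limit-lem}. Two choices of $a_1$ differ by an exact form. Since $a'_1$ vanishes near $\fB$, formula \eqref{Stokes-eq} with $\chi=1$ and $\wt a=\ov{a'_1}$ shows that they give the same limit. The same applies to $a'_1$.
\end{proof}

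\begin{remark}
The hypothesis of Proposition \ref{criterion-prop} is a cohomological form of the vanishing of massless tadpoles and of mass renormalization, which is derived from spacetime supersymmetry in \cite[Sec.\ 8]{W1}. We have not verified it.
\end{remark}

\appendix

\section{An estimate for Gaussian integrals}\label{estimate-sec}

Let $\Theta$ be as in \eqref{Theta-eq}. We assume that $\Theta_0$ varies in a compact family of real quadratic forms, each of which is positive definite on the common kernel of the $\ell_e^0$ when $k=0$. Choose $T_*$ so large that the forms $T_*\sum\ell_e^0(p)^2+\Theta_0(p,0)$ are uniformly positive definite. As above, $Y(x)$ denotes the form $|p|^2+\sum x_e\ell_e^0(p)^2$, and $\kappa_\vartheta=\max_{s\in\Lambda}\re(e^{\ii\vartheta}s)$.

\begin{lemma}\label{Gauss-lem}
Fix $\vartheta_0<\pi/2$. There exists a constant $C'$ with the following property. Let $E_1\sqcup E_2$ be a partition of the set of edges, let $|\vartheta|\le\vartheta_0$ and $x_e>0$, and set $T_e=T_*+e^{\ii\vartheta}x_e$ on $E_1$ and $T_e=T_*+x_e$ on $E_2$. Then for every polynomial $P$ one has
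$$\Bigl|\int_{\R^{10g}}P\,e^{-\Theta}dp\Bigr|\le C\det Y(x)^{-5}\exp\Bigl(\kappa_\vartheta\sum_{E_1}x_e+C'\sum_{E_2}x_e\Bigr).$$
The constant $C$ is independent of $x$, $\vartheta$ and $\Theta_0$, and it depends on $P$ only through bounds for its degree and its coefficients.
\end{lemma}

\begin{proof}
Contract the edges of $E_2$, and view the resulting graph as an electrical network with resistances $x_e$ and sources $k_i$. The current in this network is linear in $k$. It is bounded independently of $x$, because a unit current between two vertices is at most $1$ on each edge. Using a fixed linear section, we can write this current as $(\ell_e(p_0))_{e\in E_1}$, with $p_0\in V^g$ bounded.

By Kirchhoff's law, $p_0$ is a critical point of $\sum_{E_1}x_e\ell_e^2$. The critical value is the ratio of the Symanzik polynomials of the network (see \cite{BW}):
$$W=\frac{\sum_Fk_F^2\prod_{e\notin F}x_e}{\sum_{F'}\prod_{e\notin F'}x_e}.$$
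Here $F'$ runs over the spanning trees, $F$ runs over the spanning forests with two components, and $k_F$ is the momentum entering one component. Every $F$ is obtained from a spanning tree by deleting an edge. Hence the coefficients of the $k_F^2$ in $W$ are nonnegative, with sum at most $\sum_{E_1}x_e$. Since $0\in\Lambda$, we get $-W\in(\sum_{E_1}x_e)\Lambda$, and so
\begin{equation}\label{W-eq}
-\re(e^{\ii\vartheta}W)\le\kappa_\vartheta\sum_{E_1}x_e.
\end{equation}

The real part of the quadratic term of $\Theta$ in $p$ is at least $c\,Y(x)$, for some $c>0$ depending on $\vartheta_0$. So we can shift the contour to $p=p_0+p'$ with $p'$ real. Set $X=1+\sum_{E_2}x_e$. As a polynomial in $p'$, the function $\Theta$ has the constant term $e^{\ii\vartheta}W+O(X)$. Its linear term is $2\sum_{E_2}x_e\,\ell_e(p_0)\cdot\ell_e^0(p')$ plus a linear form with bounded coefficients. By the Cauchy--Schwarz inequality, this linear term is $O\bigl(X^{1/2}\,Y(x)(p')^{1/2}\bigr)$. Therefore
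$$\re\Theta\ge\re(e^{\ii\vartheta}W)-C'X+\frac c2\,Y(x)(p').$$
Finally, since $p_0$ is bounded and $Y(x)\ge1$, the integral of $|P(p_0+p')|\exp(-\frac c2Y(x)(p'))$ over $\R^{10g}$ is $O(\det Y(x)^{-5})$. Together with \eqref{W-eq}, this proves the lemma.
\end{proof}

\end{document}
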